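\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{fact}[thm]{Fact}
\theoremstyle{definition}
\newtheorem{definition}[thm]{Definition}

\newcommand{\SP}{\mathsf{SP}}
\newcommand{\CP}{\mathsf{CP}}
\newcommand{\TS}{\mathsf{Ts}}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\Ex}{\mathbb E}
\newcommand{\bB}{\mathbf B}
\newcommand{\C}{\mathcal C}

\title{Tight depth lower bounds in Stabbing Planes\\ for Tseitin contradictions}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
\emph{Stabbing Planes} is the proof system that branches on integer linear inequalities. It refutes the \emph{Tseitin contradictions} over the $n\times n$ grid in depth $O(\log^2 n)$. The best lower bound so far, due to Dantchev, Galesi, Ghani and Martin, is $\Omega(\log n)$.

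We close this gap. Every refutation has depth $\Omega(\log^2 n)$, and every refutation of depth at most $n^{1-\epsilon}$ has length $n^{\Omega(\log n)}$. Both bounds are optimal and hold for coefficients of any size. More generally, depth $\Omega(\log^2 t)$ is necessary over every connected graph of treewidth $t$, which also settles the case of bounded-degree expanders. The same argument gives length lower bounds $n^{\Omega(\log n)}$ over the grid for treelike Cutting Planes and for Cutting Planes in space $n^{1-\epsilon}$.

The proofs use a new \emph{reflection method}. It combines entropy with a sumset inequality to show that a polyhedron defined by few inequalities has to be very small if it determines many parities.
\end{abstract}

\section{Introduction}

When a backtracking algorithm fails to satisfy a formula, its search tree is a proof of unsatisfiability. Integer programming solvers produce proofs in the same way, but they reason with linear inequalities. Their rounding steps are modelled by \emph{Cutting Planes} ($\CP$) \cite{CCT}, and their branching steps by \emph{Stabbing Planes} ($\SP$) \cite{BFI}. An $\SP$ refutation splits repeatedly into the cases $\mathbf a\mathbf x\le b-1$ and $\mathbf a\mathbf x\ge b$, for integral $\mathbf a$ and $b$, until each case is an infeasible linear program.

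We study the \emph{depth} of such trees and their \emph{length}, that is, the number of branchings. Our subject is the Tseitin contradiction $\TS(G,\omega)$, which prescribes the parity of the degree of each vertex in a subgraph of $G$ so that the degrees have an odd sum. We write $H_n$ for the $n\times n$ grid.

\subsection{Previous works and motivations}

Beame et al.\ \cite{BFI} refuted $\TS(G,\omega)$ in $\SP$ in depth $O(D+\log^2|V|)$, for any graph $G=(V,E)$ of maximum degree $D$. Over $H_n$ this gives depth $O(\log^2n)$ and length $n^{O(\log n)}$. Dadush and Tiwari \cite{DT} converted these refutations into $\CP$ refutations of quasipolynomial length. Two kinds of lower bound are known for $\SP$, and neither comes close to these upper bounds.

\begin{enumerate}
\item Reductions to communication complexity give almost linear depth bounds for lifted formulas \cite{BFI}. Monotone interpolation gives length bounds $2^{n^{\Omega(1)}}$ for clique-colouring formulas and for random formulas of logarithmic width \cite{GlPf}. For Tseitin contradictions of bounded degree, however, two players can find a false clause with logarithmic communication, so these reductions do not help (see \cite{BFI,FGI}).

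\item Dantchev, Galesi, Ghani and Martin \cite{DGGM} gave direct geometric arguments that apply to formulas without lifting. For $\TS(H_n,\omega)$ their \emph{covering method} gives length $\Omega(n^{1.04})$, and hence depth $\Omega(\log n)$. It relies on lower bounds for essential covers of the cube \cite{LR,YY}, and the later bound of Sauermann and Xu \cite{SX} raises the length to $n^{4/3-o(1)}$. Since essential covers of linear size exist \cite{LR}, further progress on them cannot give more than logarithmic depth.
\end{enumerate}

Linear depth lower bounds for Tseitin contradictions are known in semantic $\CP$ \cite{FGI}, but the upper bound above shows that they do not carry over to $\SP$. The gap between $\log n$ and $\log^2 n$ is pointed out in the conclusions of \cite{DGGM}. We know of no earlier superlogarithmic bound on the $\SP$ depth of Tseitin contradictions over any graphs of bounded degree.

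\subsection{Contributions and techniques}

Fix $0<\epsilon<1$. The constants in the exponents below may depend on $\epsilon$. We prove the following results.

\begin{enumerate}
\item The $\SP$ depth of $\TS(H_n,\omega)$ is $\Theta(\log^2 n)$. The least length of a refutation of depth at most $n^{1-\epsilon}$ is $n^{\Theta(\log n)}$ (Corollary~\ref{cor:grid}).

\item Over any connected graph of treewidth $t$, the $\SP$ depth is $\Omega(\log^2t)$. In particular it is $\Theta(\log^2|V|)$ over bounded-degree expanders (Corollary~\ref{cor:tw}).

\item There are bounded-degree graphs with $N$ edges over which every $\SP$ refutation of depth at most $N^{1-\epsilon}$ has length $N^{\Omega(\log N)}$ (Corollary~\ref{cor:benes}).

\item A $\CP$ refutation of $\TS(H_n,\omega)$ that is treelike, or that keeps at most $n^{1-\epsilon}$ inequalities in memory, has length $n^{\Omega(\log n)}$ (Corollary~\ref{cor:grid}).
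\end{enumerate}

Our length bounds do need the restriction on depth or space. We do not prove a superpolynomial bound for unrestricted refutations, and we return to this in Section~\ref{sec:concl}.

\medskip
\noindent\emph{The reflection method.} Take a random assignment that violates the equation of exactly one vertex $v$. A shallow refutation gives disjoint polyhedra, each defined by few inequalities, such that the one containing the assignment names $v$. Now create about $r$ further violations, in such a way that $v$ cannot be told apart from a constant fraction of them. The polyhedra then name $v$ with probability $O(1/r)$.

Our main inequality says that under this perturbation a polyhedron of probability $\pi$ keeps probability about $\pi^{1+1/q}$, where $q$ is of order $\log n$. If there are $s$ polyhedra, it follows that $s^{-1/q}=O(1/r)$. As $r$ is a power of $n$, we get $s=n^{\Omega(\log n)}$.

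To create two violations we complement three edge-disjoint paths with the same ends. This changes the assignment by a vector $w/2$, where $w$ is a sum of three moves that preserve all parities. An entropy argument shows that the values of a few linear forms are distributed along long arithmetic progressions in the direction $w$. The perturbed points are midpoints of these progressions, so convexity and a sumset inequality put many of them inside the polyhedron.

Several ingredients come from earlier work. Assignments with a single violation go back to Urquhart \cite{Urq}, and complementing disjoint cycles in them is central to \cite{DGGM}. Moving violations along disjoint paths is used by G\"o\"os and Pitassi \cite{GoPi}. The comparison of one violation with several follows G\"o\"os, Jain and Watson \cite{GJW}, and ultimately Razborov's argument for disjointness \cite{Raz}. The sources of the individual lemmas are given where they appear.

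Section~\ref{sec:prelim} contains the definitions. Section~\ref{sec:method} develops the method and proves the main theorem, which Section~\ref{sec:lb} applies to the two proof systems and to particular graphs.

\section{Preliminaries}\label{sec:prelim}

We write $[k]=\{1,\dots,k\}$, and $\log$ for the logarithm to base $2$. A \emph{$d$-cell} is the set of solutions, in a real vector space, of at most $d$ linear inequalities. The inequalities have real coefficients and may be strict.

\subsection{Proof systems}

Let $\mathcal F$ be a system of linear inequalities with no Boolean solution. Its members are called \emph{axioms}.

\begin{definition}[\cite{BFI}]
An $\SP$ \emph{refutation} of $\mathcal F$ is a binary tree in which the two edges leaving each inner node are labelled $\mathbf a\mathbf x\le b-1$ and $\mathbf a\mathbf x\ge b$, for some integral $\mathbf a$ and $b$. For each leaf, the axioms and the labels on the path to it must have no common real solution. The \emph{length} is the number of inner nodes, and the \emph{depth} is the height of the tree.
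\end{definition}

For $\CP$ we allow all sound inferences, so our bounds also hold for the usual rules of \cite{CCT}.

\begin{definition}
A $\CP$ \emph{refutation} of $\mathcal F$ of \emph{length} $T$ and \emph{space} $S$ is a sequence $\C_0,\dots,\C_T$ of sets of at most $S$ linear inequalities, where $\C_0$ is empty and $\C_T$ has no Boolean solution. Each $\C_t$ contains at most one inequality outside $\C_{t-1}$. This inequality is an axiom, or else holds at all Boolean solutions of $\C_{t-1}$.
\end{definition}

A treelike refutation with $T$ lines and at most two premises per inference can be written in length $T$ and space $O(\log T)$, by always deriving first the premise with the larger subtree.

\subsection{Tseitin contradictions}

Throughout, $G=(V,E)$ is a connected graph and $\omega:V\to\{0,1\}$ has odd sum. An assignment $x\in\{0,1\}^E$ \emph{violates} $v$ if $\sum_{e\ni v}x_e\not\equiv\omega(v)\pmod 2$. The system $\TS(G,\omega)$ consists of the bounds $0\le x_e\le1$ and, for each vertex $v$, the \emph{axioms of $v$}. These are the clauses saying that $v$ is not violated, written as inequalities.

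Complementing $x$ on the edges of a path changes the status of the two ends and of no other vertex. Since $G$ is connected, every set $U\subseteq V$ of odd size is therefore the set of vertices violated by some assignment. We let $\mu_U$ be the uniform distribution on these assignments.

\subsection{Entropy}

Let $\Delta(X,Y)$ be the total variation distance between the laws of $X$ and $Y$. For a random vector $Z$, the function $w\mapsto\Delta(Z,Z+w)$ is subadditive. Mutual information $I$ is measured with natural logarithms. We use two standard facts \cite{CT}.

\begin{fact}\label{fact:info}
Let $\sigma_1,\dots,\sigma_L$ be independent, and let $X$ take at most $e^H$ values.
\begin{enumerate}
\item $\sum_j I(\sigma_j;X)\le H$.
\item The distance between the law of $X$ and its conditional law given $\sigma_j$ has expectation at most $\sqrt{I(\sigma_j;X)/2}$ (Pinsker's inequality).
\end{enumerate}
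\end{fact}

\section{The reflection method}\label{sec:method}

The method rests on an inequality for sums of independent vectors. Fix positive integers $r,L,m$ with $rL\le m$, and split $[rL]$ into $r$ \emph{groups} of size $L$. For each $j\in[rL]$ we are given four vectors $y_j(1),\dots,y_j(4)$ in a real vector space. Their \emph{reflections} through their mean are
\[
y_j^*(k)=\frac12\sum_{l=1}^4y_j(l)-y_j(k).
\]
Let $\sigma_1,\dots,\sigma_{rL}$ be independent and uniform in $[4]$. For $B\subseteq[rL]$ put
\[
Y_B=\sum_{j\in B}y_j^*(\sigma_j)+\sum_{j\notin B}y_j(\sigma_j).
\]
Finally, form a random set $\bB$ by drawing a uniform index from each group and keeping it with probability $1/2$. All these choices are independent.

\begin{thm}[Reflection inequality]\label{thm:refl}
Let $d,h$ be positive integers and let $q\ge1$. Suppose that
\[
25\,r^2\,4^q\,dh\ln(8m+4)\le L,
\]
and put $\delta=d(4m+1)(3/4)^h$. Then every $d$-cell $K$ satisfies
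\[
\Pr[Y_{\bB}\in K]\ \ge\ \tfrac13\Pr[Y_\emptyset\in K]^{1+1/q}-2\delta .
\]
\end{thm}

We first treat sums that take few values, and then reduce the general case to this one.

\subsection{Sumsets and progressions}

For $a\in\Z^r$, let $\zeta(a)$ be the number of zero coordinates of $a$. The first lemma is the standard compression argument for sumsets, as in Bollob\'as and Leader \cite{BL}.

\begin{lem}\label{lem:sumset}
Let $A\subseteq\prod_{i=1}^r\{0,\dots,M_i-1\}$. The same box contains a set $A'$ with $|A'|=|A|$ and
\[
|A+A|\ge\sum_{a\in A'}2^{r-\zeta(a)} .
\]
\end{lem}

\begin{proof}
Fix a coordinate $i$. For $u\in\Z^{r-1}$, let $A_u$ be the set of $i$th coordinates of those points of $A$ whose other coordinates are $u$. To \emph{compress} $A$ is to replace every $A_u$ by $\{0,\dots,|A_u|-1\}$. The fibre of $A+A$ over a point $p$ has size at least the maximum of $|A_u|+|A_{u'}|-1$ over nonempty fibres with $u+u'=p$. For the compressed set this is an equality. So compression preserves $|A|$ and does not increase $|A+A|$.

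A compression that changes the set decreases the sum of all coordinates of its points. After finitely many compressions we therefore reach a set $A'$ that is closed downwards in the box. If $a\in A'$ and $\beta\in\{0,1\}^r$ vanishes wherever $a$ does, then $2a-\beta=a+(a-\beta)$ lies in $A'+A'$. These points are distinct, because $2a-\beta$ determines $\beta$ by parity.
\end{proof}

The second lemma cuts an almost invariant distribution into long progressions.

\begin{lem}\label{lem:prog}
Let $Z$ be a random vector with finite support, let $w$ be a vector, and let $\gamma>0$. There is a random triple $(z,M,c)$ such that
\begin{enumerate}
\item $z+cw$ has the law of $Z$;
\item given $(z,M)$, the integer $c$ is uniform in $\{0,\dots,M-1\}$;
\item $\Pr[c=0]\le\Delta(Z,Z+w)+\gamma$.
\end{enumerate}
\end{lem}

\begin{proof}
If $w=0$, take $z=Z$, a constant $M\ge1/\gamma$, and an independent uniform $c$.

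Otherwise let $p(y)=\Pr[Z=y]$. Draw $Z$, and then draw $t$ uniformly from $[0,p(Z))$. Given $t$, the vector $Z$ is uniform on $\{y:p(y)>t\}$. This set splits into maximal progressions of difference $w$. Let $z,z+w,\dots,z+(M-1)w$ be the one that contains $Z$, and write $Z=z+cw$. The first two claims follow. Moreover $c=0$ exactly when $p(Z-w)\le t$, and this has probability
\[
\sum_y\max\{0,\,p(y)-p(y-w)\}=\Delta(Z,Z+w). \qedhere
\]
\end{proof}

\subsection{Sums with few values}

A long sum of independent steps that has small entropy is almost invariant under a typical step. This idea is familiar from the work of Kaimanovich and Vershik \cite{KV}; compare also \cite{CS}. We combine it with the two lemmas above.

\begin{lem}\label{lem:few}
Let $H>0$ and $q\ge1$ satisfy $25r^24^qH\le L$. Suppose that, for each group, the sum of the vectors $y_j(\sigma_j)$ over the group takes at most $e^H$ values. Then every convex set $K$ satisfies
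\[
\Pr[Y_{\bB}\in K]\ge\tfrac13\Pr[Y_\emptyset\in K]^{1+1/q}.
\]
\end{lem}

\begin{proof}
Fix a group and let $X$ be its sum. For $j$ in the group and $k\in[4]$, put
\[
Z_j=X-y_j(\sigma_j),\qquad
w_{j,k}=2\bigl(y_j^*(k)-y_j(k)\bigr)=\sum_{l\ne k}\bigl(y_j(l)-y_j(k)\bigr).
\]
The vector $Z_j$ is independent of $\sigma_j$. Hence $Z_j+y_j(l)$ has the law of $X$ given $\sigma_j=l$. Put $\eta_{j,l}=\Delta(Z_j+y_j(l),X)$. By subadditivity and the triangle inequality,
\[
\Delta(Z_j,Z_j+w_{j,k})\le\sum_{l\ne k}(\eta_{j,l}+\eta_{j,k}).
\]
The average of the right side over $k$ is $6\cdot\frac14\sum_l\eta_{j,l}$, which is at most $\sqrt{18\,I(\sigma_j;X)}$ by Fact~\ref{fact:info}(2). Averaging also over $j$, and using Fact~\ref{fact:info}(1) and concavity, we get
\begin{equation}\label{eq:inv}
\Ex_{j,k}\,\Delta(Z_j,Z_j+w_{j,k})\le\sqrt{18H/L}<5\sqrt{H/L}\le\frac{2^{-q}}r .
\end{equation}

Now do the following independently for each group $i\in[r]$. Draw a uniform index $j_i$ from the group and a uniform $k_i\in[4]$, and put $w_i=w_{j_i,k_i}$. Draw $(z_i,M_i,c_i)$ by applying Lemma~\ref{lem:prog} to $Z_{j_i}$ and $w_i$. Draw also an independent uniform bit $b_i$. By \eqref{eq:inv}, a small enough $\gamma$ gives $\Pr[c_i=0]\le2^{-q}/r$. The coordinates of $c=(c_1,\dots,c_r)$ are independent, so
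\begin{equation}\label{eq:moment}
\Ex\,2^{q\zeta(c)}\le(1+1/r)^r<3 .
\end{equation}
Define the random affine map
\[
F(a)=\sum_{i=1}^r\bigl(y_{j_i}(k_i)+z_i+a_iw_i\bigr),\qquad a\in\R^r .
\]
Then $F(c)$ has the law of $Y_\emptyset$. Since $y_{j_i}(k_i)+w_i/2=y^*_{j_i}(k_i)$, the vector $F(c+b/2)$ has the law of $Y_{\bB}$.

Condition on all the $j_i,k_i,z_i,M_i$. This fixes $F$. The vector $c$ is now uniform in $\prod_i\{0,\dots,M_i-1\}$, and $2c+b$ is uniform in $\prod_i\{0,\dots,2M_i-1\}$. Let $A$ be the set of points $a$ of the first box with $F(a)\in K$, and take $A'$ from Lemma~\ref{lem:sumset}. If $2c+b\in A+A$, then $F(c+b/2)$ is the midpoint of two points of $K$, so it lies in $K$. The conditional probability that $F(c+b/2)\in K$ is therefore at least
\[
\frac{|A+A|}{2^r\prod_iM_i}\ \ge\ \frac1{\prod_iM_i}\sum_{a\in A'}2^{-\zeta(a)} .
\]

Let $\chi$ be the indicator of the event $c\in A'$, and remove the conditioning. We have shown that $\Pr[Y_{\bB}\in K]\ge\Ex[\chi2^{-\zeta(c)}]$. Also $\Ex\chi=\Pr[Y_\emptyset\in K]$, because $|A'|=|A|$. H\"older's inequality gives
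\[
\Ex\chi\le\bigl(\Ex[\chi2^{-\zeta(c)}]\bigr)^{q/(q+1)}\bigl(\Ex\,2^{q\zeta(c)}\bigr)^{1/(q+1)} .
\]
By \eqref{eq:moment}, $\Ex[\chi2^{-\zeta(c)}]\ge3^{-1/q}(\Ex\chi)^{1+1/q}$, and the lemma follows.
\end{proof}

\subsection{Arbitrary coefficients}

A linear form with large coefficients can take exponentially many values. We round it to one with few values, while hardly changing its comparison with any threshold. The proof uses a maximal dissociated set, as in the inverse Littlewood--Offord theorems of Tao and Vu \cite{TV}.

\begin{lem}\label{lem:round}
Suppose that the $y_j(k)$ are real numbers, and let $h$ be a positive integer. There are real numbers $\tilde y_j(k)$, with corresponding sums $\tilde Y_B$, such that
\begin{enumerate}
\item for every $J\subseteq[rL]$, the sum $\sum_{j\in J}\tilde y_j(\sigma_j)$ takes at most $(8m+4)^h$ values;
\item for every $B\subseteq[rL]$ and $t\in\R$,
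\[
\Pr\bigl[\operatorname{sgn}(Y_B-t)\ne\operatorname{sgn}(\tilde Y_B-t)\bigr]\le(4m+1)(3/4)^h,
\]
where $\operatorname{sgn}$ takes values in $\{-1,0,1\}$.
\end{enumerate}
\end{lem}

\begin{proof}
If $h>rL$, take $\tilde y=y$. Assume from now on that $h\le rL$.

A \emph{system} is a list of differences $y_j(k)-y_j(l)$ with $k\neq l$, using each index $j$ at most once. Its \emph{separation} is the least absolute value of a combination of its members with coefficients in $\{-1,0,1\}$, not all zero. The empty system has infinite separation. Let $\tau\ge0$ be the largest separation of a system with $h$ members, and let $\Sigma$ be a maximal system of separation greater than $\tau$. Deleting members does not decrease the separation, so $\Sigma$ has fewer than $h$ members.

If $\Sigma$ uses $j$, put $\tilde y_j=y_j$. Otherwise, by maximality, each $y_j(k)-y_j(1)$ is within $\tau$ of a combination $g_{j,k}$ of the members of $\Sigma$ with coefficients in $\{-1,0,1\}$. In this case put $\tilde y_j(k)=y_j(1)+g_{j,k}$.

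Consider a sum as in the first claim. The indices used by $\Sigma$ contribute one of at most $4^h$ values. The others contribute a constant plus a combination of the members of $\Sigma$ with integer coefficients in $[-m,m]$. This gives at most $4^h(2m+1)^h$ values, as claimed.

For the second claim, note that each $y_j(k)$ has moved by at most $\tau$, and so each $y_j^*(k)$ has moved by at most $2\tau$. Hence $|Y_B-\tilde Y_B|\le2m\tau$. If $\tau=0$ we are done. Otherwise it suffices to bound the probability that $|Y_B-t|\le2m\tau$.

Take a system with $h$ members and separation $\tau$. Call the index $j$ of a member $y_j(k)-y_j(l)$ \emph{free} if $\sigma_j\in\{k,l\}$. Condition on the set of free indices and on $\sigma_j$ for all other $j$. Reflection changes only the sign of a difference. So, if there are $f$ free indices, $Y_B$ is uniform on $2^f$ numbers at mutual distance at least $\tau$. At most $4m+1$ of them are within $2m\tau$ of $t$. Finally $f$ is binomial with parameters $h$ and $1/2$, so $\Ex\,2^{-f}=(3/4)^h$.
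\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:refl}]
Reflection commutes with linear maps. After applying the linear forms that define $K$, we may thus assume that the vectors lie in $\R^d$ and that $K$ imposes at most one threshold condition on each coordinate.

Apply Lemma~\ref{lem:round} to each coordinate. For every $B$, the probabilities of $Y_B\in K$ and $\tilde Y_B\in K$ differ by at most $\delta$. The rounded vectors satisfy the hypothesis of Lemma~\ref{lem:few} with $H=dh\ln(8m+4)$. Therefore
\[
\Pr[Y_{\bB}\in K]\ge\tfrac13\Pr[\tilde Y_\emptyset\in K]^{1+1/q}-\delta\ge\tfrac13\Pr[Y_\emptyset\in K]^{1+1/q}-2\delta,
\]
where the last step uses that $p\mapsto p^{1+1/q}$ is $2$-Lipschitz on $[0,1]$.
\end{proof}

\subsection{Main theorem}

A \emph{theta} joining two distinct vertices is the union of three edge-disjoint paths between them. The method applies to graphs that contain many disjoint thetas with prescribed ends.

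\begin{definition}
The graph $G$ is \emph{$m$-linked} if it has disjoint vertex sets $P$ and $Q$, of sizes $m+1$ and $m$, with the following property. For every injection $f:Q\to P$ there are $m$ edge-disjoint thetas, one joining $u$ to $f(u)$ for each $u\in Q$.
\end{definition}

\begin{definition}
Let $G$ be $m$-linked. A \emph{locator} of \emph{size} $s$ and \emph{width} $d$ consists of pairwise disjoint $d$-cells $K_1,\dots,K_s\subseteq\R^E$ with labels $v_1,\dots,v_s\in P$, subject to the following condition. If $v$ is uniform in $P$ and $x$ is drawn from $\mu_{\{v\}}$, then with probability at least $1/2$ the point $x$ lies in a cell labelled $v$.
\end{definition}

\begin{thm}\label{thm:main}
Let $0<\epsilon<1$, let $m$ be large enough in terms of $\epsilon$, and let $G$ be $m$-linked. Every locator of width at most $m^{1-\epsilon}$ has size $s$ with
\[
\log s\ge\frac{\epsilon^2}{40}\log^2m .
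\]
\end{thm}

\begin{proof}
We may assume that $\log s\le\log^2m$. Set
\[
d=\lfloor m^{1-\epsilon}\rfloor,\quad r=\lfloor m^{\epsilon/6}\rfloor,\quad q=\log r,\quad L=\lfloor m/r\rfloor,\quad h=\lceil\log^3m\rceil .
\]
Then $25r^24^qdh\ln(8m+4)=O(m^{1-\epsilon/3}\log^4m)$, while $L\ge m^{1-\epsilon/6}-1$. For large $m$, Theorem~\ref{thm:refl} therefore applies, and its error term satisfies $2s\delta\le1/r$.

Write $Q=\{u_1,\dots,u_m\}$ and draw a uniform bijection $f:\{0,\dots,m\}\to P$. As a function of $f$, choose edge-disjoint thetas $\Theta_j$ joining $u_j$ to $f(j)$, for $j\in[rL]$. Put $v=f(0)$ and draw $x$ from $\mu_{\{v\}}$. Draw $\bB$ independently, and let $x'$ be the result of complementing $x$ on $\Theta_j$ for every $j\in\bB$. For $t\in[s]$ define
\[
p_t=\Pr[v=v_t\text{ and }x\in K_t],\qquad p_t'=\Pr[v=v_t\text{ and }x'\in K_t].
\]
By the definition of a locator, $\sum_tp_t\ge1/2$. We bound $\sum_tp'_t$ from both sides.

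\smallskip
\emph{Upper bound.} Complementing a theta changes the status of exactly its two ends. So, given $f$ and $\bB$, the point $x'$ has law $\mu_U$, where
\[
U=f(\bB\cup\{0\})\cup\{u_j:j\in\bB\}.
\]
In particular $x'$ and $v$ are independent given $U$. Knowing $U$ amounts to knowing $\bB$ and the set $f(\bB\cup\{0\})$. Given these, $v$ is uniform among the $|\bB|+1$ elements of that set. The cells are disjoint, so $x'$ selects at most one label. Hence
\begin{equation}\label{eq:upper}
\sum_tp'_t\le\Ex\,\frac1{|\bB|+1}=2^{-r}\sum_{k=0}^r\binom rk\frac1{k+1}\le\frac2{r+1}.
\end{equation}

\emph{Lower bound.} Complementing two of the three paths of $\Theta_j$ preserves the set of violated vertices. These operations generate a group of order $4^{rL}$ that acts freely on the support of $\mu_{\{v\}}$. Condition on $f$ and on the orbit of $x$. Then
\[
x=x_0+\sum_{j=1}^{rL}y_j(\sigma_j),
\]
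where $x_0$ is fixed and vanishes on the thetas, the $y_j(k)$ are Boolean vectors supported on $\Theta_j$, and the $\sigma_j$ are independent and uniform in $[4]$. Each edge of $\Theta_j$ has value $1$ in exactly two of the four vectors $y_j(k)$. It follows that $y_j^*(k)$ is the complement of $y_j(k)$ on $\Theta_j$. Thus $x=x_0+Y_\emptyset$ and $x'=x_0+Y_{\bB}$.

Let $\pi$ and $\pi'$ be the conditional probabilities of the events defining $p_t$ and $p'_t$. If $f(0)\ne v_t$, both are zero. Otherwise we apply Theorem~\ref{thm:refl} to the $d$-cell $K_t-x_0$. In both cases $\pi'\ge\frac13\pi^{1+1/q}-2\delta$. Averaging and using convexity gives $p'_t\ge\frac13p_t^{1+1/q}-2\delta$. By convexity once more,
\begin{equation}\label{eq:lower}
\sum_tp'_t\ge\frac13\,s^{-1/q}\Bigl(\sum_tp_t\Bigr)^{1+1/q}-2s\delta\ge\frac{s^{-1/q}}{12}-\frac1r .
\end{equation}

Together, \eqref{eq:upper} and \eqref{eq:lower} give $s^{1/q}\ge r/36$. Therefore
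\[
\log s\ge\log r\cdot\log(r/36)=(1-o(1))\frac{\epsilon^2}{36}\log^2m. \qedhere
\]
\end{proof}

\section{Lower bounds for Tseitin contradictions}\label{sec:lb}

\subsection{Lower bounds in Stabbing Planes}

A leaf of an $\SP$ refutation need not identify a false axiom. As in the depth lower bounds of \cite{BFI}, a few more queries find one.

\begin{thm}\label{thm:sp}
Let $0<\epsilon<1$, let $m$ be large enough in terms of $\epsilon$, and let $G$ be $m$-linked. Every $\SP$ refutation of $\TS(G,\omega)$ of depth at most $m^{1-\epsilon}$ has length at least $m^{(\epsilon^2/50)\log m}$. Every $\SP$ refutation of $\TS(G,\omega)$ has depth at least $\frac1{200}\log^2m$.
\end{thm}

\begin{proof}
Take a refutation of length $s$ and depth $d\le m^{1-\epsilon}$. The inequalities on the path to a leaf define a $d$-cell $K$, and different leaves give disjoint cells. Write each axiom as $\alpha(x)\ge0$ with $\alpha$ affine. By Farkas' lemma, some nonnegative combination $g$ of these functions $\alpha$ is negative on all of $K$. For $u\in P$, let $g_u$ be the part of $g$ that comes from the axioms of $u$.

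Suppose that $x\in K$ is Boolean and violates only $v\in P$. All terms of $g$ outside $g_v$ are nonnegative at $x$. So for every $X\subseteq P$,
\[
\sum_{u\in X}g_u(x)<0\quad\Longleftrightarrow\quad v\in X .
\]
Number the vertices of $P$ with $\ell=\lceil\log(m+1)\rceil$ bits. For each bit position, apply this test to the set $X$ of vertices that have a $1$ there. The outcomes split $K$ into $2^\ell\le2m$ cells, and they determine $v$. Doing this at every leaf gives a locator of size at most $2m(s+1)$ and width $d+\ell\le m^{1-0.99\epsilon}$. By Theorem~\ref{thm:main},
\[
\log\bigl(2m(s+1)\bigr)\ge\frac{(0.99\epsilon)^2}{40}\log^2m,
\]
which implies the first claim for large $m$.

For the second claim take $\epsilon=1/2$. A refutation of depth $d$ either has $d>\sqrt m$, or has length $s$ with $d\ge\log s\ge\frac1{200}\log^2m$.
\end{proof}

The depth enters the first claim only through the width of the cells. That claim therefore also holds at any depth, provided that each path uses at most $m^{1-\epsilon}/2$ different coefficient vectors $\mathbf a$.

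\subsection{Lower bounds in Cutting Planes}

The usual way to find a false axiom from a refutation of small space is a binary search through its memory contents \cite{HN,BFI}. We search with a large branching factor, which keeps the number of cells polynomial in the length.

\begin{thm}\label{thm:cp}
Let $0<\epsilon<1$, let $m$ be large enough in terms of $\epsilon$, and let $G$ be $m$-linked. Every $\CP$ refutation of $\TS(G,\omega)$ in space at most $m^{1-\epsilon}$ has length at least $m^{(\epsilon^3/500)\log m}$. Every treelike $\CP$ refutation has length $m^{\Omega(\log m)}$.
\end{thm}

\begin{proof}
Let $\C_0,\dots,\C_T$ be a refutation in space $S\le m^{1-\epsilon}$. We may assume that $\log T\le\log^2m$. Put $b=\lfloor m^{\epsilon/3}\rfloor$ and $k=\lceil\log T/\log b\rceil$.

Given a Boolean point $x$, we maintain an interval $[t_0,t_1]$ such that $x$ satisfies $\C_{t_0}$ but not $\C_{t_1}$. We start with $[0,T]$. In one round we cut the interval into at most $b$ pieces, as evenly as possible. We test the inequalities held in memory at the cut points, in chronological order, and stop at the first false one. The outcome identifies a piece with the same property. A round makes at most $bS$ tests and has at most $(b-1)S+1\le bS\le m$ outcomes.

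After at most $k$ rounds we have found $t$ such that $x$ satisfies $\C_{t-1}$ but not $\C_t$. The new inequality of $\C_t$ is false at $x$, so it is an axiom of a violated vertex. The outcomes of the search thus form a locator of size at most $m^k$ and width at most $kbS\le m^{1-\epsilon/2}$; cells that name a vertex outside $P$ are discarded. Theorem~\ref{thm:main} gives $k\ge\frac{\epsilon^2}{160}\log m$, and hence
\[
\log T\ge(k-1)\log b\ge(1-o(1))\frac{\epsilon^3}{480}\log^2m .
\]
For the last claim, a treelike refutation with $\log T\le\log^2m$ can be written in space $O(\log^2m)$.
\end{proof}

\subsection{Lower bounds over the grid}

\begin{lem}\label{lem:grid}
For $n\ge7$, the grid $H_n$ is $m$-linked with $m=\lfloor(n-4)/3\rfloor$.
\end{lem}

\begin{proof}
Write the vertices as pairs (row, column) in $[n]^2$. Let $P=\{(3i,1):i\in[m+1]\}$ and $Q=\{(1,3j):j\in[m]\}$. Suppose that $(3i,1)$ is matched with $(1,3j)$. For each $\alpha\in\{-1,0,1\}$, take the path that follows straight segments through
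\[
(3i,1),\quad(3i+\alpha,1),\quad(3i+\alpha,3j+\alpha),\quad(1,3j+\alpha),\quad(1,3j).
\]
Over the whole matching, at most one path travels along any given row or column other than the first. An edge of the first row or column is used only by a path that ends at one of its endpoints, and by at most one such path. So all the paths are edge-disjoint.
\end{proof}

Theorems~\ref{thm:sp} and~\ref{thm:cp}, applied with $\epsilon/2$, and the upper bound of \cite{BFI} now give the following.

\begin{cor}\label{cor:grid}
Fix $0<\epsilon<1$.
\begin{enumerate}
\item The least depth of an $\SP$ refutation of $\TS(H_n,\omega)$ is $\Theta(\log^2n)$.
\item The least length of such a refutation of depth at most $n^{1-\epsilon}$ is $n^{\Theta(\log n)}$.
\item Every $\CP$ refutation of $\TS(H_n,\omega)$ that is treelike, or has space at most $n^{1-\epsilon}$, has length $n^{\Omega(\log n)}$.
\end{enumerate}
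\end{cor}

\subsection{Lower bounds over graphs of large treewidth}

The paths of Lemma~\ref{lem:grid} cross at vertices, so they need not remain edge-disjoint in a graph that only has a grid minor. We avoid crossings by taking all paths to be translates of one curve, an idea close to the drawings of Pach and Wenger \cite{PW}.

\begin{lem}\label{lem:minor}
If $G$ has $H_n$ as a minor and $n\ge17m^2$, then $G$ is $m$-linked.
\end{lem}

\begin{proof}
Put $D=6m+2$. Inside $H_n$ take a subgrid with coordinates $(a,b)$, where $0\le a\le2mD$ is the column and $|b|\le D$ is the height. The \emph{terminals} are $t_k=(kD,0)$ for $0\le k\le2m$. The first $m+1$ of them will give $P$, and the others will give $Q$.

Given a matching of the last $m$ terminals into the first $m+1$, number its pairs $1,\dots,m$. Let $\lambda(k)$ be the number of the pair containing $t_k$, with $\lambda(k)=0$ for the unmatched terminal. By the choice of $D$, there is a function $\phi:\{0,\dots,2mD\}\to\{-6m,\dots,0\}$ such that
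\[
|\phi(a+1)-\phi(a)|\le1,\qquad\text{and}\qquad \phi(a)=-6\lambda(k)\ \text{ whenever }|a-kD|\le1 .
\]
Let $\Gamma$ be the path that goes from each $(a,\phi(a))$ to $(a+1,\phi(a))$ and then to $(a+1,\phi(a+1))$. In each column it occupies one vertex or two adjacent vertices. Its vertical translates by different even numbers are therefore vertex-disjoint.

For pair number $l$, take the translates of $\Gamma$ by $6l-2$, $6l$ and $6l+2$, between the columns of its two terminals. The middle one ends at the terminals. Join the ends of the other two to the terminals by vertical segments of length $2$. The paths of any other pair meet these two columns only at heights of absolute value at least $4$. We thus get vertex-disjoint thetas, each made of three internally disjoint paths. Whatever the matching, a theta leaves its left terminal upwards, downwards and to the right, and leaves its right terminal upwards, downwards and to the left.

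Represent the grid minor by disjoint trees in $G$, one for each grid vertex, and by one edge of $G$ for each grid edge. The three edges just listed at a terminal end at three vertices of its tree, not necessarily distinct. Their median in the tree is joined to them by three edge-disjoint, possibly trivial, paths. These medians do not depend on the matching, and we take them as the vertices of $P$ and $Q$. Every inner vertex of one of our grid paths lies on that path only, so the path can be continued through the corresponding tree. This gives the required thetas in $G$.
\end{proof}

We use the polynomial grid-minor theorem.

\begin{thm}[Chekuri and Chuzhoy \cite{CC}]
There is a constant $\gamma>0$ such that every graph of treewidth $t$ has $H_n$ as a minor for some $n=\Omega(t^\gamma)$.
\end{thm}

\begin{cor}\label{cor:tw}
There is a constant $c>0$ such that the following holds for every connected graph $G$ of large enough treewidth $t$. Every $\SP$ refutation of $\TS(G,\omega)$ has depth at least $c\log^2t$, and every one of depth at most $t^c$ has length at least $t^{c\log t}$.
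\end{cor}

\begin{proof}
By the grid-minor theorem and Lemma~\ref{lem:minor}, $G$ is $m$-linked for some $m=\Omega(t^{\gamma/2})$. Apply Theorem~\ref{thm:sp} with $\epsilon=1/2$.
\end{proof}

With the upper bound of \cite{BFI}, this shows that the depth is $\Theta(\log^2|V|)$ for all connected graphs of bounded degree and treewidth $|V|^{\Omega(1)}$. These include the bounded-degree expanders.

\subsection{Lower bounds up to almost linear depth}

Over the grid, our length bound reaches depth almost $\sqrt N$, where $N$ is the number of variables. A better connected graph takes it to depth almost $N$.

The $k$-dimensional Bene\v{s} network is a connected graph of maximum degree $4$ with $\Theta(k2^k)$ edges, $2^k$ inputs and $2^k$ outputs. Every bijection from the inputs to the outputs is realized by disjoint paths (see \cite[Section~3.2]{Lei}). Let $G_k$ consist of three copies of this network, with corresponding inputs identified and corresponding outputs identified.

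\begin{cor}\label{cor:benes}
Fix $0<\epsilon<1$, and let $N$ be the number of edges of $G_k$. Every $\SP$ refutation of $\TS(G_k,\omega)$ of depth at most $N^{1-\epsilon}$ has length $N^{\Omega(\log N)}$. The same holds for $\CP$ refutations in space at most $N^{1-\epsilon}$.
\end{cor}

\begin{proof}
Let $P$ be the set of inputs and let $Q$ contain all outputs but one. Routing a matching once in each copy shows that $G_k$ is $m$-linked with $m=2^k-1=\Omega(N/\log N)$. For large $k$ we have $N^{1-\epsilon}\le m^{1-\epsilon/2}$, so Theorems~\ref{thm:sp} and~\ref{thm:cp} apply.
\end{proof}

\section{Conclusions}\label{sec:concl}

Over grids and bounded-degree expanders, the refutations of \cite{BFI} have optimal depth up to a constant factor. Their length is optimal, up to the constant in the exponent, even among refutations that are allowed a small polynomial depth.

The main remaining question is whether length $N^{\Omega(\log N)}$ is necessary at every depth. Since $\SP$ simulates $\CP$ \cite{BFI}, this would also show that the refutations of \cite{DT} are optimal. Locators alone cannot answer it. On a graph of bounded degree, testing the axioms one after another gives a locator of size and width $O(N)$. The graphs $G_k$ thus show that the width $m^{1-\epsilon}$ in Theorem~\ref{thm:main} cannot be raised to $m^{1+\epsilon}$. A bound for deeper refutations would have to use that the leaves also exclude fractional points, as the arguments of \cite{DGGM} do.

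\end{document}
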